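\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bB{{\mathbb B}}
\newcommand\bC{{\mathbb C}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cW{{\mathcal W}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fr{{\mathfrak r}}
\newcommand\rd{{\mathrm d}}
\newcommand\ve{\varepsilon}
\newcommand{\round}[1]{\lfloor#1\rfloor}
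\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal diffusion approximation]{Optimal diffusion approximation for quasistatic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dobbs and Stenlund proved that the fluctuations of a quasistatic system of expanding circle maps, driven along an $\eta$-H\"older curve, converge weakly to a diffusion. We couple the two processes so that the uniform distance between their paths is of order $n^{-\min(\eta,1/2)}\log n$, without any nondegeneracy assumption. In the Wasserstein metric this order is optimal for every $\eta$, logarithm included. The main step is a Koml\'os--Major--Tusn\'ady theorem for dependent, nonstationary sequences. It gives a Brownian approximation with logarithmic error for arbitrary sequences of uniformly expanding circle maps. It also proves the conjecture of Cuny, Dedecker, Korepanov and Merlev\`ede that nonuniformly expanding maps with exponential return times satisfy the almost sure invariance principle with rate $O(\log n)$.
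\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A quasistatic dynamical system (QDS), as defined by Dobbs and Stenlund~\cite{DS}, applies $n$ maps in succession while these maps move slowly along a fixed curve. For expanding circle maps and a random initial point, the main theorem of~\cite{DS} says that the centered and rescaled Birkhoff sums converge in law to a diffusion as $n\to\infty$. Its proof uses compactness and gives no information at a given level~$n$.

At a given level there are two sources of error. Birkhoff sums are not Gaussian, and their variance is not exactly the one predicted by the instantaneous equilibria. We determine the size of both. The first is the harder one: its correct order was only conjectured even for the doubling map.

\subsection{Preceding literature}
The theorem of~\cite{DS} was extended to intermittent maps in~\cite{Le}. For the model of~\cite{DS}, Hella~\cite{He} estimated the Wasserstein distance to the limit at a \emph{single time}. His bound is $O(n^{-\eta'}+n^{-1/2}\log n)$ under a nondegeneracy assumption and $O(n^{-\eta'/2}+n^{-1/6}\log n)$ without one, for any $\eta'<\eta$.

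For whole paths, consider a sequence of expanding maps whose Birkhoff sums have variance~$s_n^2$. Dolgopyat and Hafouta~\cite{DH} proved an almost sure Brownian approximation with error $O(s_n^{1/2+\epsilon})$. Liu and Wang~\cite{LW} obtained the corresponding Wasserstein rate $O(s_n^{-1/2+\epsilon})$ for the self-normalized path. For linearly growing variance this is $n^{-1/4+\epsilon}$. Fleming-V\'azquez and Wang~\cite{FW} list the improvement of that exponent as an open problem, even for stationary systems.

For independent summands the optimal error is logarithmic, by theorems of Koml\'os, Major and Tusn\'ady~\cite{KMT}, Sakhanenko~\cite{Sa} and Zaitsev~\cite{Za}. Merlev\`ede and Rio~\cite{MR} extended this to geometrically ergodic Markov chains by regeneration. For functions of independent variables, errors $o(n^{1/p})$ were obtained in~\cite{BLW,KW}. Cuny, Dedecker, Korepanov and Merlev\`ede~\cite{CDKM} reached $O(\log^2n)$ for a single nonuniformly expanding map with exponential return times, and conjectured $O(\log n)$.

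Several of our tools have a history. Our abstract hypothesis is a nonstationary form of the Nagaev--Guivarc'h eigenvalue equation, also called the multiplicative Poisson equation~\cite{KM}; sequential versions appear in~\cite{HK,DH}. Gou\"ezel~\cite{Go} derived strong approximations with error $n^{1/4+\epsilon}$ from spectral information, using band-limited smoothing. G\"otze and Zaitsev~\cite{GZ} showed that smooth, almost Gaussian summands admit especially accurate couplings. Stein kernels entered strong approximation through Chatterjee~\cite{Ch}, and their use along a Gaussian interpolation to bound transport distances is due to Ledoux, Nourdin and Peccati~\cite{LNP}. Logarithmic corrections to the Lipschitz continuity of diffusion coefficients were studied in~\cite{KHK}. The two devices that we believe to be new are the triangular truncation in Proposition~\ref{prop:indep} and the reduction to independent summands in Section~\ref{sec:abstract}.

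\subsection{How the paper is organized}
Sections~\ref{sec:model} and~\ref{sec:results} contain the model and the results. Section~\ref{sec:overview} states the abstract theorem behind them and explains the strategy. After fixing notation in Section~\ref{sec:notation}, we prove probabilistic estimates in Section~\ref{sec:prelimI} and dynamical ones in Section~\ref{sec:prelimII}. The theorems are proved in Sections~\ref{sec:abstract}--\ref{sec:tower}. Numbered statements of~\cite{DS} refer to its arXiv version of April 2015.

\section{The model}\label{sec:model}
We work under the assumptions of~\cite{DS}. Let $\fm$ be Lebesgue measure on $\bS=\bR/\mathbb Z$, and fix $\lambda>1$ and $A_*>0$. The class $\cM$ consists of the $C^2$ maps $T:\bS\to\bS$ with $T'\ge\lambda$ and $|T''|\le A_*$. It carries the metric
\[
d_{C^1}(T_1,T_2)=\sup_x d(T_1x,T_2x)+\|T_1'-T_2'\|_\infty .
\]
A \emph{QDS with exponent} $\eta\in(0,1)$ consists of an $\eta$-H\"older curve $\gamma:[0,1]\to\cM$ and maps $T_{n,k}\in\cM$, $0\le k\le n$, such that
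\[
\sup_{n\ge1}\ n^\eta\sup_{0\le t\le1}d_{C^1}(T_{n,\round{nt}},\gamma_t)<\infty .
\]
Let $f:\bS\to\bR$ be Lipschitz continuous. For $T\in\cM$, denote by $\hat\mu_T$ its absolutely continuous invariant probability measure, and put
\[
\hat\sigma_T^2=\lim_{m\to\infty}\frac1m\Var_{\hat\mu_T}\Bigl(\sum_{k<m}f\circ T^k\Bigr),\qquad \hat\sigma_t=\hat\sigma_{\gamma_t}.
\]
With $x_{n,k}=T_{n,k}\circ\dots\circ T_{n,1}(x)$ and a standard Brownian motion $W$, the processes to be compared are
\[
\chi_n(x,t)=n^{-\frac12}\int_0^{nt}\bigl(f(x_{n,\round s})-\fm[f(x_{n,\round s})]\bigr)\,\rd s,
\qquad
\chi(t)=\int_0^t\hat\sigma_s\,\rd W_s ,\qquad t\in[0,1].
\]
The initial point $x$ has a law $\mu$, which may differ from the measure $\fm$ used for centering.

\section{Results}\label{sec:results}

\subsection{The rate of convergence}
Define
\[
\fr_n=n^{-\min(\eta,\frac12)}\log n .
\]

\begin{thm}\label{thm:main}
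Consider a QDS with exponent $\eta$, and let $\mu$ be absolutely continuous. For each $n\ge2$ there is a coupling of $\chi_n$ and $\chi$ such that the following hold.

(i) The random variables $\fr_n^{-1}\|\chi_n-\chi\|_\infty$, $n\ge2$, form a tight family.

(ii) If $\mu$ has a Lipschitz density, there is $C>0$ such that, for all $n\ge 2$,
\[
\bE\exp\Bigl(\frac{\|\chi_n-\chi\|_\infty}{C\,\fr_n}\Bigr)\le2 .
\]

(iii) If moreover $\eta>\frac12$, then for all $n\ge2$ and $y\ge0$,
\[
\bP\bigl(n^{\frac12}\|\chi_n-\chi\|_\infty>C\log n+y\bigr)\le e^{-y/C}.
\]
\end{thm}

\begin{remark}
A centering is admissible in the sense of~\cite{DS} when it changes $\chi_n$ by a process tending to zero in probability. Thus part~(i) contains \cite[Theorem~3.6]{DS}. Part~(ii) gives $\cW_p(\chi_n,\chi)=O(\fr_n)$ for every $p<\infty$, where $\cW_p$ is the Wasserstein distance on $C^0([0,1],\bR)$ with the supremum norm. The coefficient $\hat\sigma_t$ is allowed to vanish anywhere.
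\end{remark}

\subsection{Optimality}

\begin{thm}\label{thm:sharp}
(i) For every QDS with $\hat\sigma_t\not\equiv0$ there is $c>0$ such that, for any initial measure and any couplings,
\[
\lim_{n\to\infty}\bP\bigl(\|\chi_n-\chi\|_\infty\ge c\,n^{-\frac12}\log n\bigr)=1 .
\]

(ii) Let $\eta<\frac12$, $f(x)=\cos2\pi x$ and $\mu=\fm$. There are a QDS with exponent $\eta$ and $c>0$ such that $\cW_1(\chi_n,\chi)\ge c\,n^{-\eta}\log n$ for all large $n$.
\end{thm}

Hence $\fr_n$ is the exact Wasserstein rate in the class of systems with exponent $\eta$. For $\eta\ge\frac12$ it is the exact rate of every individual system with a nonzero limit.

\subsection{Generalizations}
Slow variation of the maps is only needed to identify the variance. Let $(T_k)_{k\ge1}\subset\cM$ be arbitrary, and let $f_k:\bS\to\bR$ have uniformly bounded Lipschitz norms. For $x$ with law $\fm$, put
\[
x_k=T_k\circ\dots\circ T_1(x),\qquad \bar S_k=\sum_{j<k}\bigl(f_j(x_j)-\bE f_j(x_j)\bigr),\qquad s_k^2=\bE\bar S_k^2 .
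\]

\begin{thm}\label{thm:seq}
There is $C>0$, depending only on $\lambda$, $A_*$ and $\sup_k\|f_k\|_{\Lip}$, with the following property. For each $n$, the probability space can be enlarged to carry a Brownian motion $W$ with
\[
\bE\exp\Bigl(C^{-1}\max_{k\le n}\bigl|\bar S_k-W(s_k^2)\bigr|\Bigr)\le2+s_n^2 .
\]
If $s_n\to\infty$, there is also a Brownian motion with $\bar S_n=W(s_n^2)+O(\log s_n)$ almost surely.
\end{thm}

The case $d=1$ of the next theorem is the conjecture stated in the introduction of~\cite{CDKM}. The class of maps is recalled in Section~\ref{sec:tower}.

\begin{thm}\label{thm:tower}
Let $T$ be a nonuniformly expanding map whose return time has an exponential moment, and let $\mu$ be its physical invariant measure. Let $f$ be an $\bR^d$-valued H\"older observable with $\mu(f)=0$. On an enlarged probability space there are independent, identically distributed, centered Gaussian vectors $Z_k$ such that
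\[
\sum_{k<n}f\circ T^k=\sum_{k<n}Z_k+O(\log n)\quad\text{almost surely.}
\]
\end{thm}

\section{Overview of proofs}\label{sec:overview}
Let $\cG_0\supset\cG_1\supset\cdots$ be sigma-algebras, and let $X_k$ be bounded, $\cG_k$-measurable random vectors in $\bR^d$. Write $\bB_r=\{z\in\bC^d:|z|<r\}$. Suppose we are given holomorphic functions $\Lambda_k$ and $\psi_k$ on $\bB_r$ which vanish at $0$ and are real for real $z$. The $\Lambda_k$ are deterministic, while $\psi_k(z)$ is random and $\cG_k$-measurable. We assume that for some $A\ge1$ and some numbers $v_k\in[0,1]$:

\begin{itemize}
\item[(A1)] $\bE\bigl[e^{z\cdot X_k+\psi_k(z)}\,\big|\,\cG_{k+1}\bigr]=e^{\Lambda_k(z)+\psi_{k+1}(z)}$ for $z\in\bB_r$.
\item[(A2)] $\nabla\Lambda_k(0)=0$, the matrix $\Gamma_k=\nabla^2\Lambda_k(0)$ satisfies $\Gamma_k\ge v_k\mathrm I$, and
\[
\Bigl|\sum_{k\in J}\Lambda_k\Bigr|\le A\Bigl(1+\sum_{k\in J}v_k\Bigr)\quad\text{on $\bB_r$, for every finite interval $J$.}
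\]
\item[(A3)] $H_k=\sup_{\bB_r}|\psi_k|$ satisfies $\bE e^{H_k}\le A$.
\end{itemize}
We speak of the \emph{bounded case} if also $H_k\le A$ for all $k$. In that case put $V_n=2+\sum_{k<n}v_k$. Otherwise put $V_n=2+n$.

\begin{thm}\label{thm:abstract}
Assume (A1)--(A3). There is $C=C(d,r,A)$ such that the following hold on an enlarged probability space.

(i) For each $n$ there are independent vectors $Z_k\sim N(0,\Gamma_k)$, $k<n$, jointly independent of $\cG_n$, such that $\Delta=\max_{l\le n}|\sum_{k<l}(X_k-Z_k)|$ satisfies $\bP(\Delta>C\log V_n)\le C/V_n$. In the bounded case, $\bE e^{\Delta/C}\le V_n$.

(ii) If $V_n\to\infty$, there are independent vectors $Z_k\sim N(0,\Gamma_k)$, $k\ge0$, such that $\sum_{k<n}(X_k-Z_k)=O(\log V_n)$ almost surely.
\end{thm}

The idea is as follows. Cut time into blocks whose sums $Y_j$ have variance of order $m\approx\log V_n$. The function $e^{\psi_k(it)}$ is not a characteristic function. However, after multiplication by $e^{-m|t|^2}$ and truncation to small $t$, it is exponentially close to the conditional characteristic function of a vector $U$ of size $O(m)$. Likewise, the product of the $e^{\Lambda_k(it)}$ over a block is close to the characteristic function of a vector $\xi_j$ with a smooth log-concave density. Then (A1) says that, up to an exponentially small error in law,
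\[
U_j+Y_j=\xi_j+U_{j+1},
\]
with $\xi_j$ independent of $U_{j+1}$ and of the future. We realize this identity pathwise. The $U_j$ telescope, which leaves a sum of independent, smooth, almost Gaussian vectors. These are coupled to Gaussian vectors in Proposition~\ref{prop:indep}.

Theorems~\ref{thm:seq} and~\ref{thm:tower} follow by checking (A1)--(A3). For Theorem~\ref{thm:main} we must then compare $s_k^2$ with $n\int_0^{k/n}\hat\sigma_t^2\,\rd t$. Freezing the map on windows of length $\log n$ suffices if $\eta>\frac12$, and also wherever $\hat\sigma_t$ is small. Elsewhere it loses powers of $\log n$, which we recover from a cancellation at first order.

\section{Notation and definitions}\label{sec:notation}
The letters $c,C$ denote positive constants which may change from line to line. They never depend on $n$ or on the large parameters $m,M,N,K$. The product $z\cdot z'$ is bilinear on $\bC^d$, and $\Log$ is the principal logarithm. We write $\|g\|_{\Lip}=\|g\|_\infty+\Lip(g)$. Probability spaces are enlarged by adjoining independent uniform variables, which we use to sample from conditional laws.

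For $\Delta\ge0$ and $V\ge2$, we write $\Delta\preccurlyeq\log V$ if $\bE e^{\Delta/C}\le V$. By Jensen's inequality, it is enough that $\bE e^{c\Delta}\le CV^C$. By H\"older's inequality, the relation is preserved under sums of boundedly many terms. The reflection principle and a union bound give, for Brownian motion,
\begin{equation}\label{eq:modulus}
\sup\{|W_t-W_{t'}|:\ t,t'\le CV,\ |t-t'|\le C\log V\}\preccurlyeq\log V .
\end{equation}

The transfer operator of $T\in\cM$ is $\cL_Tg(x)=\sum_{Ty=x}g(y)/T'(y)$, and $\cL_k=\cL_{T_k}$. We use the following estimates from \cite[Lemmas 6.2, 6.3, 6.5 and Corollary 6.7]{DS}. Uniformly over sequences in $\cM$,
\begin{gather}
c\le\cL_k\cdots\cL_11\le C,\qquad \|\cL_k\cdots\cL_1g\|_{\Lip}\le C\lambda^{-k}\|g\|_{\Lip}+C\|g\|_\infty,\label{eq:LY}\\
\|\cL_k\cdots\cL_1g-\tilde\cL_k\cdots\tilde\cL_1g\|_\infty\le C\|g\|_{\Lip}\sum_{j\le k}d_{C^1}(T_j,\tilde T_j),\label{eq:pert}
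\end{gather}
and $\|\cL_k\cdots\cL_1g\|_{L^1}\le Ce^{-ck}\|g\|_{\Lip}$ when $\fm(g)=0$. Apply the last bound to the first half of a composition, use $\|h\|_\infty^2\le C\|h\|_{\Lip}\|h\|_{L^1}$, and apply~\eqref{eq:LY} to the second half. This yields $\vartheta\in(0,1)$ with
\begin{equation}\label{eq:mix}
\|\cL_k\cdots\cL_1g\|_{\Lip}\le C\vartheta^k\|g\|_{\Lip}\quad\text{when }\fm(g)=0 .
\end{equation}

\section{Preliminaries I: almost Gaussian densities}\label{sec:prelimI}

\subsection{From cumulant functions to densities}
Fix $d$, $r$ and $B$. Let $\cH(M)$ be the class of holomorphic functions $\Lambda$ on $\bB_r$, real for real $z$, with
\[
\Lambda(0)=0,\qquad |\Lambda|\le BM,\qquad \nabla^2\Lambda(0)\ge M\,\mathrm I .
\]
Fix a smooth even function $\kappa:\bR^d\to[0,1]$ equal to $1$ for $|t|\le\frac12$ and to $0$ for $|t|\ge1$. For $\delta<r$ define the real Schwartz function
\[
p_{\Lambda,\delta}(u)=(2\pi)^{-d}\int\kappa(t/\delta)\,e^{\Lambda(it)-it\cdot u}\,\rd t .
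\]
It has integral $1$, mean $\nabla\Lambda(0)$ and covariance $\nabla^2\Lambda(0)$, but it need not be positive.

\begin{lem}\label{lem:saddle}
There is $\delta_0\in(0,r/4]$ such that for each $\delta\le\delta_0$ there are $c,C$ with the following property. If $M\ge C$ and $\Lambda\in\cH(M)$, there is a smooth probability density $q=e^{-V}$ with mean $\nabla\Lambda(0)$ and covariance $\nabla^2\Lambda(0)$ such that $\|p_{\Lambda,\delta}-q\|_{L^1}\le e^{-cM}$ and
\begin{equation}\label{eq:convex}
cM^{-1}\mathrm I\le\nabla^2V\le CM^{-1}\mathrm I,\qquad \|\nabla^3V\|\le CM^{-2}\quad\text{on }\bR^d .
\end{equation}
\end{lem}

\begin{proof}
After a translation, and doubling $B$, we may assume $\nabla\Lambda(0)=0$. Put $p=p_{\Lambda,\delta}$, $F=\Lambda/M$ and $\Sigma=\nabla^2F(0)$, so that $\mathrm I\le\Sigma\le C\,\mathrm I$. By Cauchy's estimates we can choose $\delta_0$ so that $\|\nabla^2F-\Sigma\|\le\frac12$ for $|z|\le2\delta_0$. For $|z|\le\delta_0$ and real $t$ with $|t|\le\delta_0$, the remainder $E(z,t)=F(z+it)-F(z)-it\cdot\nabla F(z)$ then satisfies
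\begin{equation}\label{eq:taylor}
\re E(z,t)\le-\tfrac14|t|^2,\qquad E(z,t)=-\tfrac12t\cdot\Sigma t+O\bigl(|t|^2(|z|+|t|)\bigr).
\end{equation}

\emph{Shifting the contour.} For $y\in\bC^d$ let
\[
J(z,y)=(2\pi)^{-d}\int\kappa(t/\delta)\,e^{M[F(z+it)-(z+it)\cdot y]}\,\rd t,
\]
so that $J(0,y)=p(My)$, an entire function of $y$. Integration by parts turns a $z$-derivative of $J$ into a $t$-derivative of the cutoff. On the support of that derivative, $\re F(it)\le-\delta^2/16$. Integrating along the segment $[0,z]$, we find $\epsilon_1\in(0,\delta)$ such that
\begin{equation}\label{eq:shift}
|J(z,y)-p(My)|\le Ce^{-\delta^2M/32}
\end{equation}
whenever $|z|\le\epsilon_1$ and either $|y|\le\epsilon_1$, or $z,y$ are real with $z\cdot y\ge0$.

\emph{The central region.} Let $\epsilon\le\epsilon_1/4$ and $y\in\bB_{2\epsilon}$. The map $z\mapsto z-\Sigma^{-1}(\nabla F(z)-y)$ is a $\frac12$-contraction. Its fixed point $z(y)$ is holomorphic in $y$ and satisfies $\nabla F(z(y))=y$ and $|z(y)|\le2|y|$. Moreover,
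\[
F^*(y):=z(y)\cdot y-F(z(y))=\tfrac12y\cdot\Sigma^{-1}y+O(|y|^3).
\]
With $\omega=(2\pi M)^{-d/2}(\det\Sigma)^{-1/2}$, the bounds~\eqref{eq:taylor} give
\[
J(z(y),y)=\omega\,e^{-MF^*(y)}\bigl(1+O(\epsilon+M^{-\frac12})\bigr).
\]
Take $\epsilon$ small, so that in particular $|F^*|\le\delta^2/64$, and then $M$ large. By~\eqref{eq:shift}, the ratio of $p(My)$ to $\omega e^{-MF^*(y)}$ is within $\frac12$ of $1$. Therefore
\[
p(My)=\omega\exp\bigl(-\tfrac M2y\cdot\Sigma^{-1}y-G(y)\bigr),\qquad |G|\le CM\epsilon^3\ \text{ on }\bB_{2\epsilon},
\]
where $G$ is holomorphic, real for real $y$, and $C$ does not depend on $\epsilon$. For $y\in\bR^d$ define
\[
V_0(My)=-\log\omega+\tfrac M2y\cdot\Sigma^{-1}y+\kappa(y/\epsilon)G(y).
\]
By Cauchy's estimates, the $k$th derivatives of the last term are $O(M\epsilon^{3-k})$ for $k\le3$. We fix $\epsilon$ so small that $V_0$ satisfies~\eqref{eq:convex} and that $V_0(My)\ge cM|y|^2$ for $|y|\ge\epsilon/2$. Note that $e^{-V_0}=p$ for $|u|\le\epsilon M/2$.

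\emph{The tails.} For real $y$ with $|y|\ge\epsilon/2$, take $z=sy/|y|$ with a small constant $s>0$. By~\eqref{eq:taylor}, $|J(z,y)|\le Ce^{M(Cs^2-s\epsilon/2)}$. Hence~\eqref{eq:shift} gives $|p(My)|\le Ce^{-cM}$. Integration by parts also gives $|p(My)|\le C|y|^{-2d-6}$. Taking the geometric mean of the two bounds,
\[
\int(1+|u|^2)\,|p-e^{-V_0}|\,\rd u\le e^{-cM}.
\]
Finally, normalize $e^{-V_0}$, and correct its mean and covariance by an affine map within $e^{-cM}$ of the identity. This preserves~\eqref{eq:convex} up to constants. Since $|\nabla V_0(u)|\le C(1+|u|)$, it changes the density by at most $e^{-cM}$ in $L^1$, with a smaller~$c$.
\end{proof}

If $\xi$ has a density $e^{-V}$ satisfying~\eqref{eq:convex}, the Bakry--\'Emery criterion and Herbst's argument \cite[Chapter~5]{BGL} give, for every Lipschitz function $h$,
\begin{equation}\label{eq:herbst}
\bE e^{h(\xi)-\bE h(\xi)}\le e^{CM\Lip(h)^2}.
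\end{equation}

\subsection{Independent summands}
It is essential that the constant in the next proposition does not depend on $M$.

\begin{prop}\label{prop:indep}
Let $\xi_1,\dots,\xi_N$ be independent centered vectors in $\bR^d$, with densities satisfying~\eqref{eq:convex} and covariances $M\,\mathrm I\le\Sigma_j\le CM\,\mathrm I$. They can be coupled with independent vectors $G_j'\sim N(0,\Sigma_j)$ so that
\[
\max_{k\le N}\Bigl|\sum_{j\le k}(\xi_j-G'_j)\Bigr|\preccurlyeq\log(2N).
\]
\end{prop}

\begin{proof}
Appending Gaussian summands, we may assume $N=2^L$.

\emph{Step 1: Stein kernels.} Let $e^{-V}$ be the density of $\xi_j$. Consider the diffusion $\rd u_t=-\nabla V(u_t)\,\rd t+\sqrt2\,\rd W_t$, with semigroup $\mathsf P_t$. The derivative $J_t(u)$ of $u_t$ in the initial point $u$ solves $\dot J_t=-\nabla^2V(u_t)J_t$. By~\eqref{eq:convex} and Duhamel's formula,
\[
\|J_t(u)\|\le e^{-ct/M},\qquad\|J_t(u)-J_t(u')\|\le CM^{-2}te^{-ct/M}|u-u'| .
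\]
Thus $\tau_j(u)=\int_0^\infty\bE J_t(u)\,\rd t$ has Lipschitz constant at most $C$. Apply the identity $\Cov(h(\xi_j),\phi(\xi_j))=\int_0^\infty\bE[\nabla\mathsf P_th\cdot\nabla\phi(\xi_j)]\,\rd t$ to the coordinate functions $h$. It gives
\[
\bE[\xi_j\phi(\xi_j)]=\bE[\tau_j(\xi_j)\nabla\phi(\xi_j)]
\]
for smooth Lipschitz $\phi$. In particular $\bE\tau_j(\xi_j)=\Sigma_j$. Let $R_j$ be the symmetric part of $\tau_j(\xi_j)-\Sigma_j$. The $R_j$ are independent, and by~\eqref{eq:herbst},
\begin{equation}\label{eq:subg}
\bE e^{\tr(bR_j)}\le e^{CM\|b\|^2}\quad\text{for every $d\times d$ matrix $b$.}
\end{equation}
Let $R$ and $\Sigma$ be the block diagonal matrices on $(\bR^d)^N$ with blocks $R_j$ and $\Sigma_j$.

\emph{Step 2: interpolation.} Let $G\sim N(0,\Sigma)$ be independent of $\xi=(\xi_j)$. Put $g=\Sigma^{-1}G$ and $\xi^\theta=\xi\cos\theta+G\sin\theta$. Let $\tilde R$ be \emph{any} square integrable matrix function of $\xi$ whose symmetric part is $R$. For $\phi\in C_c^\infty$, Step~1 and Gaussian integration by parts give
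\[
\frac{\rd}{\rd\theta}\bE\phi(\xi^\theta)=-\sin\theta\cos\theta\;\bE\tr\bigl(R\,\nabla^2\phi(\xi^\theta)\bigr)=-\cos\theta\;\bE\bigl[\nabla\phi(\xi^\theta)\cdot\tilde Rg\bigr].
\]
So the laws of $\xi^\theta$ solve the continuity equation with velocity $-w_\theta\cos\theta$, where $w_\theta(u)=\bE[\tilde Rg\,|\,\xi^\theta=u]$.

The superposition principle \cite[Theorem~8.2.1]{AGS} states that a weakly continuous solution of the continuity equation, with square integrable velocity, is the family of marginals of a random integral curve of that velocity. Let $\omega$ be this curve. Its endpoints couple $\xi$ with a vector $G'\sim N(0,\Sigma)$, and $\xi-G'=\int_0^{\pi/2}w_\theta(\omega_\theta)\cos\theta\,\rd\theta$. Two applications of Jensen's inequality yield
\begin{equation}\label{eq:cx}
\bE e^{a\cdot(\xi-G')}\le\bE e^{a\cdot\tilde Rg}\quad\text{for all }a\in(\bR^d)^N .
\end{equation}

\emph{Step 3: the choice of $\tilde R$.} For an interval $I$ write $\Sigma_I=\sum_{i\in I}\Sigma_i$ and $G_I=\sum_{i\in I}G_i$. For $0\le\ell\le L$ put
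\[
(\Pi_\ell a)_j=\Sigma_I^{-1}\sum_{i\in I}\Sigma_ia_i,
\]
where $I$ is the dyadic interval of length $2^\ell$ containing $j$. Put $\Pi_{L+1}=0$. Define $\tilde R$ by
\[
a\cdot\tilde Rb=\sum_{\ell=0}^L(\Pi_\ell a-\Pi_{\ell+1}a)\cdot R\,(\Pi_\ell b+\Pi_{\ell+1}b).
\]
For $a=b$ the sum telescopes to $a\cdot Ra$. Hence $\tilde R$ has symmetric part $R$.

Fix $k\le N$ and a unit vector $e$, and let $a_j=e1_{j\le k}$. Let $I_\ell$ be the dyadic interval of length $2^\ell$ containing $k$, and set $I_{L+1}=I_L$. The entries of $\Pi_\ell a-\Pi_{\ell+1}a$ are bounded by $C$ and vanish outside $I_{\ell+1}$. Define $y_\ell\ge0$ by
\[
y_\ell^2=\sum_I\frac{|G_I|^2}{2^\ell M},
\]
the sum running over the (at most two) dyadic intervals $I\subset I_{\ell+1}$ of length $2^\ell$. On $I_{\ell+1}$, the entries of $\Pi_\ell g+\Pi_{\ell+1}g$ are bounded by $C(2^\ell M)^{-1/2}y_\ell$. Consequently $a\cdot\tilde Rg=\sum_j\tr(b_jR_j)$, where the $b_j$ depend only on $G$ and
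\[
M\sum_j\|b_j\|^2\le C\sum_j\Bigl(\sum_\ell2^{-\ell/2}y_\ell1_{I_{\ell+1}}(j)\Bigr)^2\le C\sum_{\ell,\ell'}2^{-|\ell-\ell'|/2}y_\ell y_{\ell'}\le C\sum_\ell y_\ell^2 .
\]
The last sum is the squared length of a centered Gaussian vector of dimension at most $2d(L+1)$. Its covariance blocks are $O(2^{-|\ell-\ell'|/2})$, so its covariance has bounded operator norm. Condition on $G$ and use~\eqref{eq:subg}. For a small constant $s>0$,
\[
\bE e^{s\,a\cdot\tilde Rg}\le\bE e^{Cs^2\sum_\ell y_\ell^2}\le2^{d(L+1)}=(2N)^d .
\]
Insert this in~\eqref{eq:cx}, and sum over $k$ and over the $2d$ signed coordinate vectors $e$.
\end{proof}

\section{Preliminaries II: sequences of maps and their variances}\label{sec:prelimII}
Throughout this section we are in the setting of Theorem~\ref{thm:seq}.

\subsection{Additive and multiplicative decompositions}
Let $\cG_k=\sigma(x_k)$, $\rho_k=\cL_k\cdots\cL_11$ and $P_kg=\cL_k(\rho_{k-1}g)/\rho_k$. Then $\bE[g(x_{k-1})|\cG_k]=P_kg(x_k)$. By~\eqref{eq:LY} and~\eqref{eq:mix},
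\begin{equation}\label{eq:Pmix}
\|P_l\cdots P_{k+1}g-\fm(\rho_kg)\|_{\Lip}\le C\vartheta^{l-k}\Lip(g).
\end{equation}
We use the decomposition of Gordin~\cite{Gor}. Put $\bar f_k=f_k-\fm(\rho_kf_k)$, $u_0=0$, and
\[
u_{k+1}=P_{k+1}(\bar f_k+u_k),\qquad M_k=(\bar f_k+u_k)(x_k)-u_{k+1}(x_{k+1}),\qquad a_k=\|M_k\|_{L^2}.
\]
Then $\|u_k\|_{\Lip}\le C$, $\bE[M_k|\cG_{k+1}]=0$, and
\begin{equation}\label{eq:gordin}
\bar S_k=\sum_{j<k}M_j+u_k(x_k),\qquad s_k^2=\sum_{j<k}a_j^2+\fm(\rho_ku_k^2).
\end{equation}

\begin{lem}\label{lem:verify}
The variables $X_k=\bar f_k(x_k)$ satisfy (A1)--(A3) in the bounded case, with $\Gamma_k=a_k^2$ and $v_k=\min(a_k^2,1)$.
\end{lem}

\begin{proof}
For a complex function $g$ with $\Lip(g)$ small, put $\mathcal N_kg=g(0)+\Log P_k(e^{g-g(0)})$. The Lipschitz functions form a Banach algebra and $P_k1=1$, so
\[
\Lip(\mathcal N_kg-P_kg)\le C\Lip(g)^2 .
\]
Define $\Psi_0=0$ and $\Psi_{k+1}=\mathcal N_{k+1}(\Psi_k+z\bar f_k)$. Iterating and using~\eqref{eq:Pmix},
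\[
\Lip(\Psi_k)\le C|z|+C\max_{j<k}\bigl(\Lip(\Psi_j)+|z|\bigr)^2 .
\]
By induction, there is $r>0$ such that for $|z|<2r$ all $\Psi_k=\Psi_k(z,\cdot)$ are defined, depend holomorphically on $z$, and satisfy $\Lip(\Psi_k)\le C|z|$.

We have $\bE[e^{z\bar S_k}|\cG_k]=e^{\Psi_k(z,x_k)}$. For small $r$, therefore, $\bE e^{z\bar S_k}$ has a holomorphic logarithm within $C|z|$ of $\Psi_k(z,0)$. Set
\[
\Theta_k(z)=\log\bE e^{z\bar S_k}-\tfrac12z^2\fm(\rho_ku_k^2),\qquad\psi_k(z)=\Psi_k(z,x_k)-\Theta_k(z),\qquad\Lambda_k=\Theta_{k+1}-\Theta_k .
\]
Then $|\psi_k|\le C$ and (A1) holds. By~\eqref{eq:gordin}, $\Lambda_k'(0)=0$ and $\Lambda_k''(0)=a_k^2$.

It remains to prove the inequality in (A2). Any interval $J$ splits into at most $1+\sum_Jv_k$ intervals $[k,l)$ with $\sum_{k\le j<l}a_j^2\le C$. Fix one of them. The variable $\bE[M_j^2|\cG_{j+1}]$ is a uniformly Lipschitz function of $x_{j+1}$, so~\eqref{eq:Pmix} gives $\bE[M_j^2|\cG_i]\le a_j^2+C\vartheta^{i-j}$ for $i>j$. Thus the martingale with differences $M_{l-1},\dots,M_k$ has bounded increments, and its remaining conditional variance is bounded by $C$ at all times. By the John--Nirenberg inequality for martingales~\cite{Ga}, such a martingale satisfies $\bE\exp(c|\sum_jM_j|)\le2$. For small $r$, iteration of (A1) now gives
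\[
\bigl|e^{\Theta_l(z)-\Theta_k(z)}\bigr|=\bigl|\bE e^{z(\bar S_l-\bar S_k)+\psi_k(z)-\psi_l(z)}\bigr|\le C,\qquad|z|<2r .
\]
By the Borel--Carath\'eodory inequality, $|\Theta_l-\Theta_k|\le C$ on $\bB_r$.
\end{proof}

\subsection{Freezing the map}
For the rest of the section, $f_k=f$.

\begin{lem}\label{lem:freeze}
Let $K\ge1$ and $k\ge2K$ be integers, and let $\vartheta^K\le\delta\le cK^{-2}$. Suppose that $T\in\cM$ and $d_{C^1}(T_j,T)\le\delta$ for $k-2K<j\le k+K$. Put $\delta'=\delta(1+K\hat\sigma_T)$. Then
\begin{equation}\label{eq:freeze}
\sum_{j=k}^{k+K-1}(a_j-\hat\sigma_T)^2\le CK^2\delta'^2,
\end{equation}
and $\fm(\rho_ku_k^2)$ is within $CK^2\delta$ of a number depending only on $T$ and $f$. Moreover, for $\tilde T\in\cM$,
\begin{equation}\label{eq:frozen}
|\hat\sigma_{\tilde T}-\hat\sigma_T|\le CK^{\frac12}\delta'\quad\text{if }d_{C^1}(\tilde T,T)\le\delta .
\end{equation}
\end{lem}

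\begin{proof}
Let $\hat\rho$ be the density of $\hat\mu_T$, and $\hat Pg=\cL_T(\hat\rho g)/\hat\rho$. Put
\[
G=\sum_{i\ge0}\hat P^i(f-\hat\mu_T(f)),\qquad\hat u=\hat PG,\qquad\hat M=G-\hat u\circ T .
\]
Then $\hat P\hat M=0$ and $\hat\mu_T(\hat M^2)=\hat\sigma_T^2$. By~\eqref{eq:pert} and~\eqref{eq:mix}, $\|\rho_j-\hat\rho\|_\infty\le CK\delta$ for $|j-k|\le K$.

Let $k-K\le j<k+K$. The preimages $y_i$ of a point $y$ under $T_{j+1}$ can be paired with its preimages $\hat y_i$ under $T$ so that $d(y_i,\hat y_i)\le\delta$. Their weights $p_i$ and $\hat p_i$ in $P_{j+1}$ and $\hat P$ have ratio $1+O(K\delta)$. Hence
\[
e_{j+1}(y):=P_{j+1}G(y)-\hat u(y)=\sum_i(p_i-\hat p_i)\hat M(\hat y_i)+O(\delta)=O\bigl(K\delta\,\hat P|\hat M|(y)+\delta\bigr).
\]
Thus $\|e_{j+1}\|_{L^2}\le C\delta'$. Since $G(x_j)-\hat u(x_{j+1})=\hat M(x_j)+O(\delta)$, we also get
\begin{equation}\label{eq:first}
\|G(x_j)-P_{j+1}G(x_{j+1})\|_{L^2}=\hat\sigma_T+O(\delta').
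\end{equation}

Let $d_j$ and $\bar e_j$ be the functions $u_j-\hat u$ and $e_j$ centered with respect to $\rho_j$, and measure them in $L^2(\rho_j\fm)$. Then $d_{j+1}=P_{j+1}d_j+\bar e_{j+1}$. Iterating $K$ times and using~\eqref{eq:Pmix} gives $\|d_j\|\le CK\delta'$ for $k\le j\le k+K$. This implies $\fm(\rho_ku_k^2)=\hat\mu_T(\hat u^2)+O(K^2\delta)$.

Finally, $M_j$ is the sum of the variable in~\eqref{eq:first} and of $d_j(x_j)-P_{j+1}d_j(x_{j+1})$. The squared norm of the latter is
\[
\|d_j\|^2-\|d_{j+1}-\bar e_{j+1}\|^2\le\|d_j\|^2-\|d_{j+1}\|^2+CK\delta'^2,\qquad k\le j<k+K.
\]
Summing over $j$ proves~\eqref{eq:freeze}. For the constant sequence $T_j=\tilde T$ we have $a_j\to\hat\sigma_{\tilde T}$, which gives~\eqref{eq:frozen}.
\end{proof}

\subsection{A smooth formula for the variance}\label{sec:window}
To expand the variance to first order we need linear coordinates for the maps. Suppose that all $T_j$ have the same degree $w$, and put $E(y)=wy$. Choose lifts to $\bR$, again denoted $T_j$, at uniformly bounded distance from $E$. The operation $h\mapsto T_j^{-1}\circ h\circ E$ is a $\lambda^{-1}$-contraction on the continuous functions with $h(y+1)=h(y)+1$. So the limits $h_j=\lim_lT_{j+1}^{-1}\circ\dots\circ T_{j+l}^{-1}\circ E^l$ exist, and $T_{j+1}\circ h_j=h_{j+1}\circ E$. Put
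\[
\theta_j=(-\log T_{j+1}'\circ h_j,\ f\circ h_j)\in C^0(\bS)^2 .
\]
For the constant sequence $T$ we write $\theta_T$. For two sequences of lifts, contraction gives
\begin{equation}\label{eq:theta}
\|\theta_j-\tilde\theta_j\|_\infty\le C\sum_{i\ge1}\lambda^{-i}\|T_{j+i}-\tilde T_{j+i}\|_{C^1}.
\end{equation}

Given $4K$ pairs $(\phi_i,g_i)\in C^0(\bS)^2$, $0\le i<4K$, define
\[
\Phi=\sum_{i<4K}\phi_i\circ E^i,\qquad\mathsf A=\sum_{K\le i<3K}g_i\circ E^i,\qquad\mathsf B=\sum_{K\le i<2K}g_i\circ E^i .
\]
Let $\nu$ be the probability measure proportional to $e^\Phi\fm$, and set
\[
\cQ=K^{-1}(\Var_\nu\mathsf A-\Var_\nu\mathsf B).
\]
We measure the arguments of $\cQ$ by the largest supremum norm of their components.

\begin{lem}\label{lem:window}
(i) We have
\[
\cQ(\theta_j,\dots,\theta_{j+4K-1})=\frac{s_{j+3K}^2-s_{j+2K}^2}K+O(K\vartheta^K),\qquad\cQ(\theta_T,\dots,\theta_T)=\hat\sigma_T^2+O(K\vartheta^K).
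\]
(ii) On the convex set where all $\|g_i\|_\infty\le\|f\|_\infty$, the second derivative of $\cQ$ is $O(K^3)$. At the point $(\theta_T,\dots,\theta_T)$ the first derivative satisfies
\[
|\mathrm D\cQ(\dot\phi,\dot g)|\le C(1+K\hat\sigma_T^2)\|\dot\phi\|+C(1+K\hat\sigma_T^2)^{\frac12}\|\dot g\| .
\]
\end{lem}

\begin{proof}
(i) Let $y$ have law $\nu$, and condition on $E^{4K}y=y'$. Then $h_j(y)$ runs over the preimages of $h_{j+4K}(y')$ under $\mathcal T=T_{j+4K}\circ\dots\circ T_{j+1}$, with probabilities proportional to $1/\mathcal T'$. The points $h_{j+i}(E^iy)$ form its orbit. For $j+K\le i\le l<j+3K$, the conditional mean of the product of the values of $f$ at times $i$ and $l$ is therefore
\[
\frac{\cL_{j+4K}\cdots\cL_{l+1}\bigl(f\,\cL_l\cdots\cL_{i+1}(f\,\cL_i\cdots\cL_{j+1}1)\bigr)}{\cL_{j+4K}\cdots\cL_{j+1}1}\bigl(h_{j+4K}(y')\bigr).
\]
By~\eqref{eq:mix}, used at both ends, this equals $\bE[f(x_i)f(x_l)]+O(\vartheta^K)$. First moments are treated in the same way. Hence $\Var_\nu\mathsf A$ and $\Var_\nu\mathsf B$ are within $CK^2\vartheta^K$ of the variances of $\bar S_{j+3K}-\bar S_{j+K}$ and $\bar S_{j+2K}-\bar S_{j+K}$. The difference of these variances is
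\[
s_{j+3K}^2-s_{j+2K}^2-2\Cov(\bar S_{j+K},\,\bar S_{j+3K}-\bar S_{j+2K}),
\]
and the covariance is $O(\vartheta^K)$. For a constant sequence, let $j\to\infty$. This gives the second formula, and also $\Var_\nu\mathsf A+\Var_\nu\mathsf B\le C(1+K\hat\sigma_T^2)$.

(ii) The derivative of $\Var_\nu\mathsf A$ is
\begin{equation}\label{eq:derivative}
\Cov_\nu\bigl((\mathsf A-\nu(\mathsf A))^2,\dot\Phi\bigr)+2\Cov_\nu(\mathsf A,\dot{\mathsf A}),
\end{equation}
and similarly for $\mathsf B$. Here $|\dot\Phi|\le4K\|\dot\phi\|$ and $|\dot{\mathsf A}|\le2K\|\dot g\|$, which gives the bound on $\mathrm D\cQ$. Differentiating again produces boundedly many terms, each with at most four factors of size $O(K)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:abstract} and~\ref{thm:seq}}\label{sec:abstract}

\subsection{Proof of Theorem~\ref{thm:abstract}}
Put $m=C_1\log V_n$ and $M=C_0m$. We shall choose $C_0\ge1$ first and then $C_1$, both large. Until then, constants do not depend on $C_0$ or $C_1$.

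Choose $0=k_0<\dots<k_N\le n$ so that the sum of the $v_k$ lies in $[M,M+1)$ on each block $[k_j,k_{j+1})$, and is less than $M$ on the remainder $[k_N,n)$. Then $N<V_n$. Put $\cF_j=\cG_{k_j}$. Let $Y_j$ and $\Lambda^j$ be the sums of $X_k$ and of $\Lambda_k$ over the $j$th block. Iterating (A1),
\begin{equation}\label{eq:block}
\bE\bigl[e^{z\cdot Y_j+\psi_{k_j}(z)}\,\big|\,\cF_{j+1}\bigr]=e^{\Lambda^j(z)+\psi_{k_{j+1}}(z)}.
\end{equation}

\emph{Step 1: densities.} We use Lemma~\ref{lem:saddle} with $B=3A+2r^2$, and put $\delta=\delta_0/2$. Define
\[
\Phi_j(z)=m\,z\cdot z+\psi_{k_j}(z),\qquad p_j=p_{\Phi_j,\delta},\qquad\tilde p_j=p_{\Lambda^j,2\delta}.
\]
The function $p_j$ is random and $\cF_j$-measurable. Since $\kappa(t/2\delta)\kappa(t/\delta)=\kappa(t/\delta)$, Fourier inversion of~\eqref{eq:block} gives the exact identity
\begin{equation}\label{eq:exact}
\bE[\,p_j(u-Y_j)\,|\,\cF_{j+1}]=(\tilde p_j*p_{j+1})(u).
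\end{equation}

We now replace these functions by probability densities. As $\Lambda^j\in\cH(M)$, Lemma~\ref{lem:saddle} provides a centered density $q_j$ which satisfies~\eqref{eq:convex}, has covariance $\nabla^2\Lambda^j(0)$, and has $\|\tilde p_j-q_j\|_{L^1}\le e^{-cM}$.

On the event $H_{k_j}\le r^2m/2$, Cauchy's estimates give $\Phi_j\in\cH(m)$ and $|\nabla\Phi_j(0)|\le rm/2$. There, let $\pi_j$ be the normalized restriction of $\max(p_j,0)$ to the ball $|u|\le rm$. By Lemma~\ref{lem:saddle} and~\eqref{eq:herbst}, $\|p_j-\pi_j\|_{L^1}\le e^{-cm}$. Off this event, let $\pi_j$ be uniform on that ball. The Schwarz lemma gives $|\psi_{k_j}(it)|\le H_{k_j}/4$ for $|t|\le\delta$, so $d+1$ integrations by parts show that always
\[
\|p_j\|_{L^1}\le C(m+H_{k_j})^{d+1}e^{H_{k_j}/4}.
\]
By (A3), it follows that $\bE\|p_j-\pi_j\|_{L^1}\le e^{-cm}$.

Consider the $\cF_{j+1}$-measurable probability densities
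\[
\alpha_j=\bE[\,\pi_j(\,\cdot-Y_j)\,|\,\cF_{j+1}],\qquad\beta_j=q_j*\pi_{j+1}.
\]
By~\eqref{eq:exact} and $\|\tilde p_j\|_{L^1}\le2$,
\begin{equation}\label{eq:TV}
\bE\|\alpha_j-\beta_j\|_{L^1}\le e^{-cm}.
\end{equation}
In the bounded case the exceptional events are empty, and~\eqref{eq:TV} holds almost surely without the expectation.

\emph{Step 2: independent summands.} Sample $U_0$ from $\pi_0$, given $\cF_0$. Suppose inductively that:
\begin{itemize}
\item $U_j$ has conditional density $\pi_j$ given $\cF_j$;
\item $\xi_0,\dots,\xi_{j-1}$ are independent, have densities $q_0,\dots,q_{j-1}$, and are jointly independent of $(U_j,\cF_j)$.
\end{itemize}
Given $\cF_{j+1}$, the vector $U_j+Y_j$ has density $\alpha_j$. Using fresh randomness, set $B_j=U_j+Y_j$ with probability $\min(1,\beta_j/\alpha_j)(U_j+Y_j)$. Otherwise sample $B_j$ from the normalized positive part of $\beta_j-\alpha_j$. Then $B_j$ has conditional density $\beta_j$, and $D_j=U_j+Y_j-B_j$ satisfies
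\[
\bP(D_j\ne0\,|\,\cF_{j+1})\le\|\alpha_j-\beta_j\|_{L^1}.
\]
Next sample $U_{j+1}$ from the density $u\mapsto q_j(B_j-u)\pi_{j+1}(u)/\beta_j(B_j)$, and put $\xi_j=B_j-U_{j+1}$. Given $\cF_{j+1}$, the pair $(\xi_j,U_{j+1})$ has density $q_j\otimes\pi_{j+1}$. The density $q_j$ is deterministic, and we have used only $U_j$, $\cF_j$ and fresh randomness. Hence the induction continues.

We obtain independent vectors $\xi_0,\dots,\xi_{N-1}$, jointly independent of $\cG_n$, with
\begin{equation}\label{eq:cohom}
Y_j=\xi_j+U_{j+1}-U_j+D_j,\qquad|U_j|\le rm,\qquad\bP(\text{some }D_j\ne0)\le Ne^{-cm}.
\end{equation}

\emph{Step 3: the defects in the bounded case.} We claim that, for a small constant $s>0$,
\begin{equation}\label{eq:defect}
\bE\bigl[e^{s|D_j|}-1\,\big|\,\cF_{j+1},U_{j+1}\bigr]\le e^{-cm}.
\end{equation}
Let $g(b)=\bE[e^{s|D_j|}-1\,|\,\cF_{j+1},B_j=b]$. Given $\cF_{j+1}$ and $B_j$, the vectors $D_j$ and $U_{j+1}$ are independent. So at $U_{j+1}=u$ the left side of~\eqref{eq:defect} equals
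\[
\int g(b)q_j(b-u)\,\rd b\le\Bigl(\int g^2\beta_j\Bigr)^{\frac12}\Bigl(\int\frac{q_j(b-u)^2}{\beta_j(b)}\,\rd b\Bigr)^{\frac12}.
\]
By Jensen's inequality, $1/\beta_j(b)\le\int\pi_{j+1}(u')/q_j(b-u')\,\rd u'$. The upper Hessian bound in~\eqref{eq:convex} gives
\[
\frac{q_j(b-u)^2}{q_j(b-u')}\le q_j(b-2u+u')\,e^{C|u-u'|^2/M}.
\]
Since $|u|,|u'|\le rm$, the second factor above is at most $e^{Cm/C_0}$.

For the first factor, note that $|D_j|\le2rm+|Y_j|+|\xi_j|$. By~\eqref{eq:block} and~\eqref{eq:herbst}, $\bE[e^{s_0|D_j|}|\cF_{j+1}]\le e^{CM}$ for some constant $s_0>0$. For $4s\le s_0$, the Cauchy--Schwarz and Jensen inequalities give
\[
\int g^2\beta_j\le\bP(D_j\ne0\,|\,\cF_{j+1})^{\frac12}\,\bE[e^{4s|D_j|}|\cF_{j+1}]^{\frac12}\le e^{-cm+CsC_0m}.
\]
Choosing $C_0$ large and then $s$ small proves~\eqref{eq:defect}.

The vectors $D_i$, $i>j$, depend only on $\cF_{j+1}$, $U_{j+1}$ and later randomness. We may therefore apply~\eqref{eq:defect} successively for $j=0,1,\dots$. For large $C_1$,
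\begin{equation}\label{eq:sumD}
\bE e^{s\sum_j|D_j|}\le(1+e^{-cm})^N\le2 .
\end{equation}

\emph{Step 4: the Gaussian sequence.} Fix $C_0$ and $C_1$ so that also $Ne^{-cm}\le1/V_n$. Couple the $\xi_j$ to Gaussian vectors $G'_j$ by Proposition~\ref{prop:indep}. The covariance of $G'_j$ is the sum of the $\Gamma_k$ over the $j$th block. Hence we can sample independent $Z_k\sim N(0,\Gamma_k)$, $k<n$, whose block sums are the $G'_j$. They depend only on the $\xi_j$ and fresh randomness, so they are independent of $\cG_n$.

It remains to control the sums inside each block, including the remainder. Let $l$ be the right endpoint of a block, and let $z\in\bB_r$ be real. By (A1),
\[
\exp\Bigl(\sum_{k\le i<l}\bigl(z\cdot X_i-\Lambda_i(z)\bigr)+\psi_k(z)-\psi_l(z)\Bigr),\qquad k=l,l-1,\dots,
\]
is a positive martingale with mean one. Let $\Delta_X$ be the largest modulus of a sum of the $X_i$ over a subinterval of a block. Apply the maximal inequality, with $z$ equal to $\pm r/2$ times a coordinate vector. By (A2),
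\[
\bP\Bigl(\Delta_X>C\bigl(M+\max_{k\le n}H_k+y\bigr)\Bigr)\le2d(N+1)e^{-y}.
\]
The same bound holds for the analogous quantity $\Delta_Z$, because the block covariances are $O(M)$. By~\eqref{eq:cohom},
\[
\Delta\le\max_{l\le N}\Bigl|\sum_{j<l}(\xi_j-G'_j)\Bigr|+2rm+\sum_j|D_j|+\Delta_X+\Delta_Z .
\]
In the bounded case each term is $\preccurlyeq\log V_n$, by Proposition~\ref{prop:indep} and~\eqref{eq:sumD}. In the general case, outside an event of probability $C/V_n$, all $D_j$ vanish and $\max_{k\le n}H_k\le2\log V_n$. This proves~(i).

\emph{Step 5: infinite sequences.} Let $n_0=0$, and for $i\ge1$ let $n_i$ be the first $n$ with $V_n\ge2^{2^i}$. Apply~(i) on each interval $[n_i,n_{i+1})$, with independent auxiliary randomness. The Gaussian vectors of the $i$th interval depend only on $\cG_{n_i}$ and their own auxiliary randomness, and they are independent of $\cG_{n_{i+1}}$. They are therefore independent of all later ones. By the Borel--Cantelli lemma, the error on the $i$th interval is almost surely $O(2^i)$. For $n_i<n\le n_{i+1}$ the accumulated error is thus $O(2^i)=O(\log V_n)$. \qed

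\subsection{Proof of Theorem~\ref{thm:seq}}
Apply Theorem~\ref{thm:abstract} through Lemma~\ref{lem:verify}, and realize $\sum_{j<k}Z_j$ as $W(\sum_{j<k}a_j^2)$. By~\eqref{eq:gordin}, $\sum_{j<k}a_j^2=s_k^2+O(1)$, and $V_n$ is comparable to $2+s_n^2$. The change of time is controlled by~\eqref{eq:modulus}. For the almost sure statement, combine~\eqref{eq:modulus} with the Borel--Cantelli lemma along $V=2^i$. \qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sharp}}\label{sec:main}
It suffices to consider large $n$. Put $\ve=n^{-\eta}$ and $K=\lceil C_2\log n\rceil$, where $C_2\ge1$ is such that $\vartheta^K\le n^{-3}$. Let $T_k=T_{n,k}$ for $k\le n$. Set $T_k=\gamma_1$ for $k>n$ and $\gamma_t=\gamma_1$ for $t>1$.

All these maps have the same degree. Lift $\gamma$ continuously, and choose the lift of $T_k$ nearest to that of $\gamma_{k/n}$. By~\eqref{eq:theta}, for all $k\ge1$ and $u\ge0$,
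\begin{equation}\label{eq:slow}
d_{C^1}(T_k,\gamma_{u/n})+\|\theta_k-\theta_{\gamma_{u/n}}\|_\infty\le C\ve(1+|k-u|)^\eta .
\end{equation}
Write $a(u)=a_{\round u}$ and $\sigma(u)=\hat\sigma_{u/n}$.

\subsection{Comparison of the variances}

\begin{prop}\label{prop:clock}
There is a deterministic function $b\ge0$ on $[0,n]$ such that
\[
\sup_{u\le n}\Bigl|\int_0^u(b^2-a^2)\Bigr|\le CK,\qquad
\int_0^n(b-\sigma)^2\le\begin{cases}C,&\eta>\frac12,\\ Cn\ve^2K^2,&\eta\le\frac12.\end{cases}
\]
\end{prop}

\begin{proof}
Put $b=\sigma$ on $[0,2K)$. For $k\ge2K$, apply Lemma~\ref{lem:freeze} with $T=\gamma_{k/n}$ and $\delta=C\ve K^\eta$. From~\eqref{eq:freeze} and~\eqref{eq:frozen},
\begin{equation}\label{eq:coarse}
\frac1K\int_k^{k+K}(a-\sigma)^2\le C\ve^2K^{1+2\eta}\bigl(1+K\sigma(k)\bigr)^2 .
\end{equation}
If $\eta>\frac12$, put $b=a$ on $[2K,n]$. Then $\int_0^n(b-\sigma)^2\le Cn^{1-2\eta}K^5\le C$.

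Now let $\eta\le\frac12$. Cover $[2K,n]$ by consecutive intervals $J=[k,k+L)$ of length $L=K^6$. Fix one, and put $T=\gamma_{k/n}$ and $\delta=C\ve K^3$. By~\eqref{eq:slow}, at times within $2L$ of $k$ all maps are $\delta$-close to $T$, and all coordinates $\theta$ are $\delta$-close to $\theta_T$. By Lemma~\ref{lem:freeze},
\begin{equation}\label{eq:crude}
|a-\hat\sigma_T|+|\sigma-\hat\sigma_T|\le CK^2\delta=o(K^{-1})\quad\text{on }[k,k+L+3K],
\end{equation}
and $\fm(\rho_ju_j^2)$ varies by at most $CK^2\delta$ on this range.

\emph{Case 1: $\hat\sigma_T\le1/K$.} Put $b=a$ on $J$. Since $\sigma\le2/K$ there, \eqref{eq:coarse} gives $\int_J(b-\sigma)^2\le CL\ve^2K^2$.

\emph{Case 2: $\hat\sigma_T>1/K$.} We claim that
\begin{equation}\label{eq:fine}
\Bigl|\int_J(a^2-\sigma^2)\Bigr|\le CL\ve K\hat\sigma_T .
\end{equation}
The quantities $K^3\delta$, $LK^3\delta^2$ and $LK\vartheta^K$ are all $O(L\ve)$, which is an admissible error. By~\eqref{eq:crude}, shifting $J$ forward by at most $3K$ changes $\sum_{j\in J}a_j^2$ by $O(K^3\delta)$. Hence~\eqref{eq:gordin} and Lemma~\ref{lem:window}(i) give
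\[
\int_Ja^2=\sum_{j\in J}\frac{s_{j+3K}^2-s_{j+2K}^2}K+O(L\ve)=\sum_{j\in J}\cQ(\theta_j,\dots,\theta_{j+4K-1})+O(L\ve).
\]
Let $\mathrm D_i$ be the derivative of $\cQ$ in its $i$th argument at $(\theta_T,\dots,\theta_T)$, and let $\mathrm D=\sum_i\mathrm D_i$. By Lemma~\ref{lem:window}(ii), each of these functionals has norm at most $C(1+K\hat\sigma_T^2)\le CK\hat\sigma_T$. Taylor's formula yields
\begin{align*}
\int_Ja^2&=L\hat\sigma_T^2+\sum_{i<4K}\sum_{j\in J}\mathrm D_i(\theta_{j+i}-\theta_T)+O(L\ve)\\
&=L\hat\sigma_T^2+\sum_{j\in J}\mathrm D(\theta_j-\theta_T)+O(L\ve).
\end{align*}
In the second line we shifted the summation index. This affects $O(K^2)$ terms, each of size $O(K\delta)$. Expanding $\cQ$ on constant arguments in the same way,
\[
\int_J\sigma^2=L\hat\sigma_T^2+\int_J\mathrm D(\theta_{\gamma_{u/n}}-\theta_T)\,\rd u+O(L\ve).
\]
As $\|\theta_{\round u}-\theta_{\gamma_{u/n}}\|_\infty\le C\ve$, subtraction proves~\eqref{eq:fine}.

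On $J$ put $b=\varrho\sigma$, where $\varrho\ge0$ is the constant for which $\int_Jb^2=\int_Ja^2$. By~\eqref{eq:crude} and~\eqref{eq:fine}, $|\varrho-1|\le|\varrho^2-1|\le C\ve K/\hat\sigma_T$. So again $\int_J(b-\sigma)^2\le CL\ve^2K^2$.

In both cases $\int_J(b^2-a^2)=0$ and $\int_J|b^2-a^2|\le CLK^2\delta\le1$. Summing over the intervals $J$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
First let $\mu=\fm$, and let $W$ be the Brownian motion of Theorem~\ref{thm:seq}. The process $u\mapsto W(\int_0^ub^2)$ has the law of $\int_0^ub\,\rd\widetilde W$ for a Brownian motion $\widetilde W$. On an enlarged space we may take the two to be equal. Then $\chi(t)=n^{-1/2}\int_0^{nt}\sigma\,\rd\widetilde W$ has the required law, and
\[
n^{\frac12}\|\chi_n-\chi\|_\infty\le C+\max_{k\le n}|\bar S_k-W(s_k^2)|+\sup_{u\le n}\Bigl|W(s_{\round u}^2)-W\Bigl(\int_0^ub^2\Bigr)\Bigr|+\sup_{u\le n}\Bigl|\int_0^u(b-\sigma)\,\rd\widetilde W\Bigr|.
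\]
The first three terms are $\preccurlyeq\log n$, by Theorem~\ref{thm:seq}, \eqref{eq:modulus}, \eqref{eq:gordin} and Proposition~\ref{prop:clock}. The last term has Gaussian tails with variance parameter $\int_0^n(b-\sigma)^2$. By Jensen's inequality, $\Delta\preccurlyeq\log n$ implies $\bE e^{\Delta/(C\log n)}\le2$. This proves~(ii). If $\eta>\frac12$, the whole right side is $\preccurlyeq\log n$, and Markov's inequality gives~(iii).

Now let $\mu$ have density $\rho$. By the maximal coupling theorem~\cite{Gol}, two processes can be coupled to agree from a random time $\mathfrak t$ onwards, where $\bP(\mathfrak t>k)$ is the total variation distance between their laws from time $k$ on. For the orbits started from $\mu$ and from $\fm$, this reads
\[
\bP(\mathfrak t>k)=\tfrac12\|\cL_k\cdots\cL_1(\rho-1)\|_{L^1}.
\]
The two resulting copies of $\chi_n$ differ by at most $2\|f\|_\infty n^{-1/2}\mathfrak t$. If $\rho$ is Lipschitz, $\mathfrak t$ has exponential tails uniformly in $n$, by~\eqref{eq:mix}. This gives~(ii) and~(iii). For general $\rho$, approximation in $L^1$ by Lipschitz densities shows that $\mathfrak t$ is tight uniformly in $n$. This gives~(i). \qed

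\subsection{Proof of Theorem~\ref{thm:sharp}}
(i) We use the classical Erd\H os--R\'enyi obstruction. The function $t\mapsto\hat\sigma_t$ is continuous by~\eqref{eq:frozen}, so $\hat\sigma_t\ge\sigma_0>0$ on some interval. Let $h=\alpha n^{-1}\log n$ with $\alpha>0$. For large $n$, that interval contains at least $n^{1/2}$ disjoint subintervals of length $h$. The increments of $\chi$ over them are independent. Each exceeds $\frac12\sigma_0(h\log n)^{1/2}$ with probability at least $n^{-1/4}$, so with probability tending to one, some increment does. The increments of $\chi_n$ never exceed $2\|f\|_\infty n^{1/2}h$. Thus, with probability tending to one,
\[
2\|\chi_n-\chi\|_\infty\ge\bigl(\tfrac12\sigma_0\alpha^{\frac12}-2\|f\|_\infty\alpha\bigr)n^{-\frac12}\log n .
\]
The bracket is positive for small $\alpha$.

(ii) Fix an integer $w\ge\max(4,2\lambda)$, and let $\gamma_t=E$ for all $t$, where $E(x)=wx$. Write $f^{(l)}=f\circ E^l$. A relation $\sum_lk_lw^l=0$ with integers $|k_l|\le3$ forces all $k_l=0$. Hence the integral of a product of the $f^{(l)}$, each to a power at most $3$, factorizes. Also $\fm(f)=\fm(f^3)=0$ and $\fm(f^2)=\frac12$. In particular $\hat\sigma_E^2=\frac12$.

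Put $R=\round{\frac12\log_w(1/\ve)}\le K$, and define a Riesz product and a map by
\[
\varphi=\re\prod_{l=0}^{R-1}\bigl(1+iR^{-\frac12}f^{(l)}\bigr)-1,\qquad T(x)=wx+w\ve\int_0^x\varphi .
\]
Then $\fm(\varphi)=0$, $|\varphi|\le3$ and $|\varphi'|\le Cw^R\le C\ve^{-1/2}$. For large $n$, therefore, $T\in\cM$ and $d_{C^1}(T,E)\le C\ve$. Setting $T_{n,k}=T$ for all $k$ (and $T_{n,k}=E$ for small $n$) defines a QDS with exponent $\eta$.

The conjugacy $h$ of Section~\ref{sec:window} is within $C\ve$ of the identity. Hence
\[
\theta_T-\theta_E=\bigl(-\ve\varphi+O(\ve^{\frac32}),\ O(\ve)\bigr).
\]
At $\theta_E$ we have $\nu=\fm$. By Lemma~\ref{lem:window} and~\eqref{eq:derivative},
\[
\hat\sigma_T^2-\tfrac12=-\frac\ve K\sum_{j<4K}\fm\bigl((\mathsf A^2-\mathsf B^2)\,\varphi\circ E^j\bigr)+O(\ve K^{\frac12}),
\]
where $\mathsf A=\sum_{K\le l<3K}f^{(l)}$ and $\mathsf B=\sum_{K\le l<2K}f^{(l)}$.

By factorization, $\fm(f^{(l)}f^{(l')}\,\varphi\circ E^j)$ equals $-1/(4R)$ if $l\ne l'$ both lie in $[j,j+R)$, and is zero otherwise. A pair at distance $q\in[1,R)$ lies in $R-q$ of these windows. The expansion of $\mathsf A^2-\mathsf B^2$ contains $2K$ ordered pairs at distance $q$. Therefore
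\[
\hat\sigma_T^2-\tfrac12=\tfrac14\ve(R-1)+O(\ve K^{\frac12})\ge c\,n^{-\eta}\log n .
\]
By~\eqref{eq:mix}, $s_n^2=n\hat\sigma_T^2+O(1)$. Theorem~\ref{thm:seq} now gives
\[
\cW_1(\chi_n,\chi)\ge\bE|\chi_n(1)|-\bE|\chi(1)|=\sqrt{2/\pi}\,(\hat\sigma_T-\hat\sigma_E)+O(n^{-\frac12}\log n).
\]
Since $\eta<\frac12$, the claim follows. \qed

\section{Proof of Theorem~\ref{thm:tower}}\label{sec:tower}
In the setting of~\cite{CDKM}, $T$ acts on a bounded metric space. There are a base $Y$ with a reference probability measure, a countable partition of $Y$ into sets $a$, and a return time $\tau$ constant on each $a$. The induced map $F=T^\tau$ sends each $a$ bijectively onto $Y$, with uniform expansion and uniformly H\"older distortion. Moreover $d(T^lx,T^ly)\le Cd(Fx,Fy)$ for $x,y\in a$ and $l\le\tau(a)$.

We need the following standard facts; see~\cite[Section~2]{KKM}. The map $F$ has an invariant probability measure $\mu_Y$ with density bounded above and below. Its normalized transfer operator is $Pg(y)=\sum_ap_a(y)g(y_a)$, where $y_a\in a$ is the preimage of $y$. For small $\beta>0$ we have $\|p_a\|_{C^\beta}\le C\mu_Y(a)$, and $P^k$ converges exponentially fast on $C^\beta(Y)$ to the projection $g\mapsto\mu_Y(g)$.

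Put $f_Y=\sum_{l<\tau}f\circ T^l$. For small $\beta$, the function $y\mapsto f_Y(y_a)$ has $C^\beta$ norm at most $C\tau(a)$. Since $\tau$ has an exponential moment, the operators
\[
P_{z,s}\,g=P(e^{z\cdot f_Y-s\tau}g)
\]
on $C^\beta(Y)$ depend holomorphically on $(z,s)$ near the origin of $\bC^d\times\bC$. So do their simple leading eigenvalue and its eigenfunction, normalized to have mean one. The $s$-derivative of the eigenvalue at the origin is $-\mu_Y(\tau)\ne0$. The implicit function theorem provides holomorphic $\Lambda(z)$ and $g_z$, real for real $z$, with
\[
P_{z,\Lambda(z)}\,g_z=g_z,\qquad\Lambda(0)=0,\qquad g_0=1 .
\]

Consider the tower $\{(y,l):y\in Y,\ 0\le l<\tau(y)\}$ with the normalized product of $\mu_Y$ and counting measure. The tower map $\hat T$ sends $(y,l)$ to $(y,l+1)$, or to $(Fy,0)$ if $l=\tau(y)-1$. It preserves this measure, and $(y,l)\mapsto T^ly$ is a factor map onto $(T,\mu)$. Define
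\[
X(y,l)=f(T^ly),\qquad\psi(z;y,l)=\Log g_z(y)+z\cdot\sum_{j<l}f(T^jy)-l\Lambda(z).
\]
The transfer operator of $\hat T$ sends $e^{z\cdot X+\psi}$ to $e^{\Lambda(z)+\psi}$. On the levels $l\ge1$ this is the definition of $\psi$, and on the base it is the equation for $g_z$.

Let $X_k=X\circ\hat T^k$, $\psi_k=\psi\circ\hat T^k$ and $\Lambda_k=\Lambda$, and let $\cG_k$ be generated by $\hat T^k$. Then (A1) holds. Since $|\psi|\le C|z|(1+l)$, so does (A3) for small $r$.

Put $M_k=X_k+\nabla\psi_k(0)-\nabla\psi_{k+1}(0)$. Differentiate the identity $\bE e^{z\cdot X_k+\psi_k(z)-\psi_{k+1}(z)}=e^{\Lambda(z)}$ twice at $0$, and use stationarity. We find
\[
\nabla\Lambda(0)=\mu(f)=0,\qquad\Gamma:=\nabla^2\Lambda(0)=\bE[M_k\otimes M_k].
\]
If $e\in\ker\Gamma$, then $e\cdot M_k=0$ almost surely. Hence $e\cdot\sum_{k<n}X_k=e\cdot(\nabla\psi_n(0)-\nabla\psi_0(0))$, which is $O(\log n)$ almost surely by (A3) and the Borel--Cantelli lemma. The orthogonal projections of the $X_k$ onto the range of $\Gamma$ satisfy (A1)--(A3), with $v_k$ a positive constant. Theorem~\ref{thm:abstract}(ii) applies to them and completes the proof. \qed

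\begin{thebibliography}{99}
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, Birkh\"auser, 2005.
\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{BLW} I.~Berkes, W.~Liu and W.~B.~Wu, Koml\'os--Major--Tusn\'ady approximation under dependence, \emph{Ann. Probab.} 42 (2014).
\bibitem{Ch} S.~Chatterjee, A new approach to strong embeddings, \emph{Probab. Theory Related Fields} 152 (2012).
\bibitem{CDKM} C.~Cuny, J.~Dedecker, A.~Korepanov and F.~Merlev\`ede, Rates in almost sure invariance principle for quickly mixing dynamical systems, \emph{Stoch. Dyn.} 20 (2020); arXiv:1811.09094.
\bibitem{DS} N.~Dobbs and M.~Stenlund, Quasistatic dynamical systems, \emph{Ergodic Theory Dynam. Systems} 37 (2017); arXiv:1504.01926.
\bibitem{DH} D.~Dolgopyat and Y.~Hafouta, Rates of convergence in CLT and ASIP for sequences of expanding maps, arXiv:2401.08802.
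\bibitem{FW} N.~Fleming-V\'azquez and Z.~Wang, Rates in the weak invariance principle for slowly mixing sequential dynamical systems, arXiv:2611.12263.
\bibitem{Ga} A.~M.~Garsia, \emph{Martingale Inequalities}, Benjamin, 1973.
\bibitem{Gol} S.~Goldstein, Maximal coupling, \emph{Z. Wahrsch. Verw. Gebiete} 46 (1979).
\bibitem{Gor} M.~I.~Gordin, The central limit theorem for stationary processes, \emph{Soviet Math. Dokl.} 10 (1969).
\bibitem{GZ} F.~G\"otze and A.~Yu.~Zaitsev, Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions, in \emph{Asymptotic Methods in Probability and Statistics with Applications}, Birkh\"auser, 2001.
\bibitem{Go} S.~Gou\"ezel, Almost sure invariance principle for dynamical systems by spectral methods, \emph{Ann. Probab.} 38 (2010).
\bibitem{HK} Y.~Hafouta and Yu.~Kifer, \emph{Nonconventional Limit Theorems and Random Dynamics}, World Scientific, 2018.
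\bibitem{He} O.~Hella, Central limit theorems with a rate of convergence for sequences of transformations, arXiv:1811.06062.
\bibitem{KW} S.~Karmakar and W.~B.~Wu, Optimal Gaussian approximation for multiple time series, arXiv:2001.10164.
\bibitem{KHK} G.~Keller, P.~J.~Howard and R.~Klages, Continuity properties of transport coefficients in simple maps, \emph{Nonlinearity} 21 (2008).
\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF, I and II, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).
\bibitem{KM} I.~Kontoyiannis and S.~P.~Meyn, Spectral theory and limit theorems for geometrically ergodic Markov processes, \emph{Ann. Appl. Probab.} 13 (2003).
\bibitem{KKM} A.~Korepanov, Z.~Kosloff and I.~Melbourne, Explicit coupling argument for non-uniformly hyperbolic transformations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 149 (2019).
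\bibitem{LNP} M.~Ledoux, I.~Nourdin and G.~Peccati, Stein's method, logarithmic Sobolev and transport inequalities, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{Le} J.~Lepp\"anen, Intermittent quasistatic dynamical systems: weak convergence of fluctuations, arXiv:1710.11371.
\bibitem{LW} Z.~Liu and Z.~Wang, Wasserstein convergence rates in the invariance principle for sequential dynamical systems, arXiv:2307.13913.
\bibitem{MR} F.~Merlev\`ede and E.~Rio, Strong approximation for additive functionals of geometrically ergodic Markov chains, \emph{Electron. J. Probab.} 20 (2015).
\bibitem{Sa} A.~I.~Sakhanenko, The rate of convergence in the invariance principle for non-identically distributed random variables with exponential moments, \emph{Trudy Inst. Mat. (Novosibirsk)} 3 (1984).
\bibitem{Za} A.~Yu.~Zaitsev, Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, \emph{ESAIM Probab. Stat.} 2 (1998).
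\end{thebibliography}

\end{document}
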